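\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\title{Sutured Floer homology and the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\co{\colon\thinspace}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\del}{\partial}
\newcommand{\SFH}{\mathit{SFH}}
\newcommand{\HFhat}{\widehat{\mathit{HF}}}
\newcommand{\HFK}{\widehat{\mathit{HFK}}}
\newcommand{\spinc}{\mathrm{Spin}^c}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}

\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exm}{Example}[section]
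\newtheorem*{rmk}{Remark}

\begin{document}

\begin{abstract}
We prove that the dimension of the sutured Floer homology of a balanced sutured manifold $(M,\Gamma)$ is determined by the homomorphisms from the fundamental groups of the components of $R_-$ to that of $M$. So is its distribution among $\spinc$--structures modulo torsion. In particular, the dimension and the sutured Floer polytope are homotopy invariants of the pair $(M,R_-)$, as was known for the Euler characteristic. The relative Maslov grading is not.

As an application, the dimension of the top knot Floer group of a knot is determined by a single push-off homomorphism of a minimal genus Seifert surface.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The relationship between Heegaard Floer homology and the fundamental group is a long-standing problem; see for instance \cite{BGW}. Its most basic form asks whether the group determines the size of the homology. Two results in this direction are known.

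The first concerns closed 3--manifolds. There the fundamental group determines the dimension of $\HFhat$ for an indirect reason. By geometrization, it determines each prime summand up to orientation, apart from the lens spaces.

The second concerns the sutured Floer homology $\SFH(M,\Gamma)$ of Juh\'asz \cite{J06}. Friedl, Juh\'asz and Rasmussen \cite{FJR} showed that its Euler characteristic is a torsion of the pair $(M,R_-)$. When $M$ is irreducible and $R_\pm$ are connected, they compute it by Fox calculus from the map $\pi_1(R_-)\to\pi_1(M)$. The homology, however, carries more information than its Euler characteristic (see \cite{Vaf}), and the argument for closed manifolds is not available. The map on fundamental groups does not determine $M$, its boundary, or the surface $R_-$, even when $M$ is irreducible.

In this paper we show that this map nevertheless determines the dimension of the homology, for every balanced sutured manifold.

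\subsection{Group systems and Poincar\'e polynomials}
We use the following version of Gabai's definition \cite{Gab}. All Floer homology groups have coefficients in $\ZZ/2$.

\begin{defn}
A \emph{sutured manifold} $(M,\Gamma)$ is a compact oriented 3--manifold $M$ without closed components, with a splitting $\del M=R_+\cup R_-$ into two subsurfaces whose common boundary $\Gamma$ meets every component of $\del M$. It is \emph{balanced} if $\chi(R_+)=\chi(R_-)$, or equivalently $\chi(M,R_-)=0$, on each component of $M$.
\end{defn}

We usually drop $\Gamma$ from the notation.

\begin{defn}
Let $M$ be a connected sutured manifold, and let $R_1,\ldots,R_n$ be the components of $R_-$. The \emph{group system} of $M$ consists of $\pi_1(M)$ and the homomorphisms $\iota_a\co\pi_1(R_a)\to\pi_1(M)$, each defined up to conjugation.

An \emph{isomorphism of group systems} is an isomorphism $\phi\co\pi_1(M)\to\pi_1(M')$ for which there are a bijection $R_a\mapsto R'_a$ of components and isomorphisms $\phi_a\co\pi_1(R_a)\to\pi_1(R'_a)$, such that $\phi\iota_a$ is conjugate to $\iota'_a\phi_a$ for all $a$.
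\end{defn}

There is no condition on $R_+$, on the sutures, or on orientations.

For a space or a pair of spaces, let $H$ denote its first homology modulo torsion, written multiplicatively. The ring $\ZZ[H]$ is an integral domain. We write $\doteq$ for equality in this ring up to multiplication by an element of $H$. Recall that the relative $\spinc$--structures on a balanced sutured manifold form an affine space over $H_1(M)$.

\begin{defn}
The \emph{Poincar\'e polynomial} of a balanced sutured manifold is
\begin{equation*}
P(M)=\sum_{\s}\dim\SFH(M,\Gamma,\s)\cdot[\s-\s_0]\in\ZZ[H(M)].
\end{equation*}
Up to $\doteq$ it is independent of the $\spinc$--structure $\s_0$. If $M$ is not balanced we set $P(M)=0$.
\end{defn}

When $H_1(M)$ is torsion free, for instance when $M\subset S^3$, this polynomial records the dimension in every $\spinc$--structure.

\subsection{Homotopy invariance}
Our main result is the following.

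\begin{THM}
\label{thm:main}
Let $M$ and $M'$ be connected balanced sutured manifolds, and let $\phi$ be an isomorphism of their group systems. Then
\begin{equation*}
\phi_*P(M)\doteq P(M').
\end{equation*}
In particular, $\dim\SFH(M,\Gamma)=\dim\SFH(M',\Gamma')$.
\end{THM}

The manifolds are not assumed to be irreducible or taut. The sutured Floer polytope of \cite{J10} is, up to translation and a fixed scaling, the Newton polytope of $P(M)$. Hence we obtain the next statement.

\begin{COR}
The dimension of $\SFH(M,\Gamma)$, and the sutured Floer polytope up to translation, are invariants of the homotopy type of the pair $(M,R_-)$.
\end{COR}

The homological grading cannot be added to theorem~\ref{thm:main}, even as a relative grading within one $\spinc$--structure. See example~\ref{exm:maslov}.

The proof rests on Johannson's description of homotopy equivalences of Haken manifolds \cite{Joh}. After a reduction, $\phi$ is realized by a map that is a homeomorphism outside a union of $I$--bundles and Seifert pieces. The difficulty is that this map may change the topology of those pieces, and may reverse the orientation of some parts of their complement while preserving that of others. Floer homology is in general sensitive to such changes. We show that they only take place along annuli, and along discs meeting the sutures in four points. For both kinds of surface there is a gluing formula that involves only graded dimensions. For the discs we obtain it from Zarev's bordered sutured pairing theorem \cite{Z09}.

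\subsection{Applications}
The top coefficient of the Alexander polynomial is the determinant of a Seifert matrix, so up to sign it can be read from one of the two push-offs of a Seifert surface. The same is true of the top knot Floer group.

\begin{THM}
\label{thm:knots}
Let $S$ and $S'$ be genus $g$ Seifert surfaces for knots $K$ and $K'$ in $S^3$. Suppose the negative push-off homomorphisms
\begin{equation*}
\pi_1(S)\to\pi_1(S^3\setminus S)\quad\text{and}\quad\pi_1(S')\to\pi_1(S^3\setminus S')
\end{equation*}
agree under some isomorphisms of their domains and of their targets. Then $\dim\HFK(K,g)=\dim\HFK(K',g)$.
\end{THM}

A second application, given in section~\ref{sec:applications}, is an invariant of those subgroups of a free group that come from sutured handlebodies.

\subsection{Further questions}
Theorem~\ref{thm:main} says that $P(M)$ is a function of the group system. It does not give a formula for that function in terms of a presentation. It would be very interesting to have one, especially if it made sense for group systems that do not come from 3--manifolds.

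We pass to homology modulo torsion in order to cancel factors $1+c$, which can be zero divisors in $\ZZ[H_1(M)]$. We do not know whether this is necessary, and we do not treat integer coefficients.

\subsection*{Organization}
In section~\ref{sec:annuli} we recall what we need about $\SFH$, and describe the effect of cutting along annuli. Section~\ref{sec:squares} does the same for discs. In section~\ref{sec:cores} we prove theorem~\ref{thm:main} for taut manifolds without essential product discs, and in section~\ref{sec:general} we reduce to that case. Section~\ref{sec:examples} contains examples, and section~\ref{sec:applications} the applications.

\section{Cutting along annuli}
\label{sec:annuli}

Whenever $N$ is obtained by cutting $M$, we compare their polynomials through the natural map $\ZZ[H(N)]\to\ZZ[H(M)]$, which we omit from the notation. The polynomial $P$ is multiplicative under disjoint union, and equals $1$ for a product sutured manifold.

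\subsection{Known results}
In our Heegaard diagrams the $\alpha$ curves bound discs on the side of $R_-$. The difference between the $\spinc$--structures of two generators is the class $\epsilon(\x,\y)\in H_1(M)$ of a cycle that runs from $\x$ to $\y$ along the $\alpha$ curves and back along the $\beta$ curves \cite[Lemma 4.7]{J06}. A \emph{product disc} is a properly embedded disc meeting $\Gamma$ transversely in two points.

\begin{prop}
\label{prop:known}
The following statements hold.
\begin{enumerate}
\item\label{it:disc} If $N$ is obtained by decomposing $M$ along a product disc, then $P(M)\doteq P(N)$.
\item\label{it:taut} If $M$ is irreducible and balanced, then $P(M)\neq0$ if and only if $M$ is taut.
\item\label{it:mirror} A homeomorphism preserving $R_+$ and $R_-$ preserves $P$, whether or not it preserves orientation.
\item\label{it:torus} A solid torus with core $x$ and $2n$ parallel sutures, each homologous to $x^{\pm p}$ with $p\geq1$, has
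\begin{equation*}
P\doteq(1+x^p)^{n-1}(1+x+\cdots+x^{p-1}).
\end{equation*}
\end{enumerate}
\end{prop}

Statement~(\ref{it:disc}) is \cite[Lemma 9.13]{J06}. It is proved by cutting a diagram along an arc that misses the curves. This respects $\epsilon$, and shows that there are no generators if $N$ is unbalanced. Statement~(\ref{it:taut}) is \cite[Proposition 9.18]{J06} and \cite[Theorem 1.4]{J08}. For~(\ref{it:mirror}), reversing the orientation of the Heegaard surface dualizes the chain complex and leaves $\epsilon$ unchanged \cite[Section 2]{FJR}. Statement~(\ref{it:torus}) is the computation for solid tori in \cite{J10}.

The inverse of a product disc decomposition is the attachment of a \emph{product handle}. By attaching such handles we can make the boundary of a connected $M$ connected. This does not change $P$, and the induced map on $H$ is injective.

We need the following special case of the decomposition formula and the adjunction inequality, from \cite[Theorem 1.3 and Section 3]{J08} and \cite[Sections 4 and 5]{J10}.

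\begin{thm}[Juh\'asz]
\label{thm:decomposition}
Let $M$ be balanced, with connected boundary. Let $S$ be a connected decomposing surface with nonempty boundary. Assume that each component of $\del S$ either runs along a suture, or is a homologically nontrivial curve in a component of $R_\pm$ that contains no other component of $\del S$. Let $N$ be the result of the decomposition.

There is an affine map $\spinc(N)\to\spinc(M)$ over $H_1(N)\to H_1(M)$, such that for $\s$ in its image, $\SFH(M,\s)$ is the direct sum of the groups $\SFH(N,\s')$ with $\s'\mapsto\s$. The image is the set where
\begin{equation*}
\left<c_1(\s,t),[S]\right>=c(S,t),
\end{equation*}
and $\SFH(M,\s)=0$ whenever the left side is smaller than the right.
\end{thm}

Here $t$ is a trivialization used to define the relative Chern class, and $c(S,t)=\chi(S)+I(S)-r(S,t)$. We only need one property of this number. For an annulus disjoint from $\Gamma$ the first two terms vanish, and the rotation number $r(S,t)$ changes sign with the orientation of $S$. So in that case $c(-S,t)=-c(S,t)$.

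\subsection{Parallel sutures}
Let $c$ be a simple closed curve in the interior of $R_+$ or $R_-$. Let $\Gamma_c$ be the union of $\Gamma$ with the boundary of an annular neighborhood of $c$. This neighborhood is assigned to the opposite region.

\begin{prop}
\label{prop:parallel}
If $c$ does not bound a disc in $R_\pm$, then
\begin{equation*}
P(M,\Gamma_c)\doteq(1+c)\,P(M,\Gamma).
\end{equation*}
\end{prop}

\begin{proof}
We may assume that $M$ is balanced, with connected boundary. Suppose $c$ lies in a component $R$ of $R_+$; the other case follows by exchanging $\alpha$ and $\beta$ below. A pushed-in copy of $R$ decomposes $(M,\Gamma_c)$ into a copy of $(M,\Gamma)$ and a manifold $N$. The latter is the product $R\times I$ with two sutures added along $c\times\{1\}$. The map on first homology is onto, so the affine map in theorem~\ref{thm:decomposition} is onto. It remains to show that $P(N)\doteq1+c$.

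Let $\Sigma$ be the connected sum of $R$ and an annulus, taken at a point of $c$ and a point of the core of the annulus. Let $\alpha$ be the neck of the sum, and let $\beta$ be the connected sum of $c$ and the core. This is a diagram for $N$. It has two generators, which differ by $c^{\pm1}$.

At most one region misses $\del\Sigma$. If there is one, it is a subsurface of $R$ of genus $g\geq1$, with one boundary component and two corners. By Lipshitz's formula \cite{Lip} its index is $1-2g$. Thus the diagram is admissible and its differential vanishes.
\end{proof}

\subsection{Annuli}
Let $A\subset M$ be a properly embedded, $\pi_1$--injective annulus disjoint from $\Gamma$. It is a \emph{product annulus} if it has one boundary component in each of $R_+$ and $R_-$.

\begin{defn}
The sutured manifold $M|A$ is obtained by cutting $M$ along $A$, and placing sutures parallel to the core on both copies of $A$. Each copy receives one suture if $A$ is a product annulus, and two otherwise.
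\end{defn}

For product annuli the next formula goes back to Ni \cite{Ni} and Juh\'asz \cite{J08,J10}. We include a proof because we need it without any homological restriction on $M$ or $\del A$.

\begin{prop}
\label{prop:annulus}
Let $c$ be the core of $A$. Then $P(M|A)\doteq P(M)$ if $A$ is a product annulus, and $P(M|A)\doteq(1+c)P(M)$ otherwise.
\end{prop}

\begin{proof}
If $M$ is unbalanced then so is $M|A$. Hence we may assume that $M$ is balanced, with connected boundary.

Let $A$ be a product annulus. Add pairs of sutures along the four curves parallel to $\del A$, one on each side of each component. This operation commutes with cutting. By proposition~\ref{prop:parallel} it multiplies both polynomials by $(1+c)^4$, which can be cancelled in $\ZZ[H(M)]$. So we may assume that the components of $\del A$ are cores of annular components of $R_\pm$.

Now theorem~\ref{thm:decomposition} applies to both $A$ and $-A$. The two inequalities show that every $\s$ with $\SFH(M,\s)\neq0$ satisfies $\left<c_1(\s,t),[A]\right>=c(A,t)$. Every such $\s$ is therefore in the image of $\spinc(M|A)$, and the formula follows. (If $M|A$ is unbalanced, it has no $\spinc$--structures and both sides vanish.)

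If $A$ is not a product annulus, let $c$ be one component of $\del A$. Then $A$ is a product annulus in $(M,\Gamma_c)$, and $(M,\Gamma_c)|A=(M,\Gamma)|A$. Apply the first case and proposition~\ref{prop:parallel}.
\end{proof}

\subsection{Seifert pieces}
\begin{defn}
A \emph{Seifert piece} is a compact, connected, oriented Seifert manifold $V$ with a nonempty set of sutures, all of which are regular fibers. We allow some boundary tori to carry no sutures and to lie in neither region. These are called \emph{open}.
\end{defn}

Let $B$ be the underlying surface of the base of $V$, and let $n\geq1$ be the number of components of $R_-$. Let $h$ be a regular fiber, and let $x_1,\ldots,x_r$ be the exceptional fibers, with multiplicities $p_1,\ldots,p_r$. Define
\begin{equation*}
Q(V)=(1+h)^{n-\chi(B)}\prod_{i=1}^r(1+x_i+\cdots+x_i^{p_i-1})\in\ZZ[H(V)].
\end{equation*}
Up to $\doteq$, this does not depend on how the fibers are oriented.

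\begin{prop}
\label{prop:seifert}
The following statements hold.
\begin{enumerate}
\item\label{it:PQ} If a Seifert piece $V$ has no open tori, then $P(V)\doteq Q(V)$.
\item\label{it:Qinv} A homotopy equivalence $(V,R_-)\to(V',R'_-)$ of Seifert pieces carries the subgroup $\left<h\right>$ to $\left<h'\right>$, and carries $Q(V)$ to $Q(V')$.
\end{enumerate}
\end{prop}

\begin{proof}
Cut $V$ along a vertical annulus with both boundary components in $R_+$. In total, $n$ increases by two and $\chi(B)$ by one. So the product of the polynomials $Q$ of the resulting pieces is $(1+h)Q(V)$. By proposition~\ref{prop:annulus}, $P$ changes in the same way. Finitely many such cuts produce solid tori, each with at most one exceptional fiber. For these, (\ref{it:PQ}) is proposition~\ref{prop:known}(\ref{it:torus}).

For~(\ref{it:Qinv}), note that $\left<h\right>$ is normal, and is the image of the fundamental group of any component of $R_-$. The quotient $\pi_1(V)/\left<h\right>$ is the free product of $1-\chi(B)$ copies of $\ZZ$ and the groups $\ZZ/p_i$. This determines $\chi(B)$ and the $p_i$. Finally, up to inversion $x_i$ is the unique $p_i$--th root of $h$ in the torsion free group $H(V)$.
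\end{proof}

\begin{rmk}
For $V=B\times S^1$, the groups in~(\ref{it:PQ}) were computed by Honda, Kazez and Mati\'c \cite{HKM}.
\end{rmk}

\begin{defn}
A connected sutured manifold is \emph{elementary} if it is unbalanced, or a product, or a Seifert piece with no open tori.
\end{defn}

\begin{cor}
\label{cor:elementary}
A homotopy equivalence $(V,R_-)\to(V',R'_-)$ of elementary manifolds carries $P(V)$ to $P(V')$.
\end{cor}

\begin{proof}
Being balanced is a homotopy invariant of the pair. By proposition~\ref{prop:seifert}, the only case left to consider is that $V$ is a product and $V'$ is a Seifert piece, or vice versa. Then $R'_-\to V'$ is a homotopy equivalence, so $n'=1$ and $\pi_1(V')=\left<h'\right>$. Hence $Q(V')\doteq1$.
\end{proof}

\section{Cutting along squares}
\label{sec:squares}

A \emph{square} in $M$ is a properly embedded disc that meets $\Gamma$ transversely in four points. In this section $F$ is a disjoint union of squares, and $M=X\cup_FW$. Each square has $X$ on one side and $W$ on the other. Both sides may be disconnected.

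\subsection{States}
A \emph{state} $\sigma$ is a set of components of $F$. We denote its complement by $\overline\sigma$. Let $X_\sigma$ be the sutured manifold obtained from $X$ by adding the squares in $\sigma$ to $R_+$, and those in $\overline\sigma$ to $R_-$.

Each $P(X_\sigma)$ is only defined up to its own translation. To keep track of how these translations are related, we regard $X$ as a bordered sutured manifold in the sense of \cite{Z09}. Each square is parametrized by the arc diagram with two segments, one point on each, and the two points matched. An admissible Heegaard diagram for $X$ then has one $\alpha$ arc for each square, and a generator $\x$ occupies the arcs in some state $o(\x)$.

This arc diagram has no Reeb chords, so its algebra is spanned by idempotents. Both bordered invariants of $X$ therefore reduce to a chain complex $\bigoplus_\sigma C(X,\sigma)$. The summand $C(X,\sigma)$ is spanned by the generators with $o(\x)=\sigma$, and its differential counts curves that avoid the boundary of the diagram.

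Any two generators, in the same state or not, have a difference $\epsilon(\x,\y)\in H_1(X,F)$. It is defined as before, except that the path in the $\alpha$ curves may end at the endpoints of the arcs \cite[Section 4]{Z09}. Regarding states as elements of $H_0(F)$, we have
\begin{equation}
\label{eq:boundary}
\del\,\epsilon(\x,\y)=o(\x)-o(\y).
\end{equation}

\begin{defn}
Fix a generator $\x_0$, and give $\x$ the degree $\epsilon(\x_0,\x)\in H(X,F)$. Let $P_\sigma(X)\in\ZZ[H(X,F)]$ be the graded dimension of the homology of $C(X,\sigma)$. If there are no generators, set $P_\sigma(X)=0$.
\end{defn}

The family $\{P_\sigma(X)\}$ is well defined up to a \emph{common} translation.

\begin{prop}
\label{prop:squares}
The following statements hold.
\begin{enumerate}
\item\label{it:state} $P_\sigma(X)$ is a translate of the image of $P(X_\sigma)$ in $\ZZ[H(X,F)]$.
\item\label{it:natural} A homeomorphism $X\to X'$ preserving $F$, $R_+$ and $R_-$ preserves the family $\{P_\sigma\}$, even if it reverses the orientation of some components.
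\item\label{it:pairing} The natural map $j\co H(M)\to H(X,F)\times H(W,F)$ is injective, and
\begin{equation*}
j_*P(M)\doteq\sum_\sigma P_\sigma(X)\,P_{\overline\sigma}(W).
\end{equation*}
\end{enumerate}
\end{prop}

\begin{proof}
Statement~(\ref{it:state}) is a special case of a result in \cite{Z10}, and can be seen directly. Erasing all $\alpha$ arcs gives a sutured diagram for $X_\varnothing$. For each square in $\sigma$, keep the arc instead, attach a band joining its endpoints, and close it up to a circle through the band. This attaches a product handle and a cancelling 2--handle. Its effect on the boundary is to cut $R_-$ across the square and to join the two adjacent pieces of $R_+$. So we get a diagram for $X_\sigma$. Its generators, and the domains between them that avoid the boundary, are those of $C(X,\sigma)$.

For~(\ref{it:natural}), transport a diagram by the homeomorphism, and reverse the orientation of its surface on the appropriate components. The complex $C(X,\sigma)$ is a tensor product over the components of $X$. The reversal dualizes some of the factors, and changes neither $o$ nor $\epsilon$. So the graded dimensions of the homology are unchanged.

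Since $H_1(F)=0$, the map
\begin{equation*}
H_1(M)\to H_1(M,F)=H_1(X,F)\oplus H_1(W,F)
\end{equation*}
is injective, and it remains so modulo torsion. The pairing theorem \cite[Section 7]{Z09} identifies the sum of the sutured complexes of $M$, over all $\spinc$--structures with given restrictions to $X$ and $W$, with the box tensor product of the corresponding bordered invariants. In the absence of Reeb chords, the total box tensor product is $\bigoplus_\sigma C(X,\sigma)\otimes C(W,\overline\sigma)$. Now~(\ref{it:pairing}) follows from the K\"unneth formula.
\end{proof}

\subsection{Blocks}
The \emph{lids} of an $I$--bundle are the components of the associated $\del I$--bundle. The rest of its boundary is the \emph{vertical boundary}.

\begin{defn}
\label{def:block}
A \emph{block} is an $I$--bundle $V$ over a compact connected surface $B$ with nonempty boundary, decorated as follows. All lids lie in the same one of $R_+$ and $R_-$. The vertical boundary contains a possibly empty family $F_V$ of disjoint squares, each a union of fibers. The rest of the vertical boundary lies in the region opposite to that of the lids.
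\end{defn}

\begin{prop}
\label{prop:blocks}
The following statements hold.
\begin{enumerate}
\item\label{it:block_elem} If $V$ is a block, then every $V_\sigma$ is elementary. If $V$ is not simply connected, then at most one $V_\sigma$ is balanced.
\item\label{it:block_inv} Let $f\co(V,F_V)\to(V',F_{V'})$ be a map of blocks that induces a bijection of squares. Suppose it is a homotopy equivalence of pairs $(V_\sigma,R_-)\to(V'_\sigma,R'_-)$ for every $\sigma$. Then $f$ carries $\{P_\sigma(V)\}$ to $\{P_\sigma(V')\}$, up to a common translation.
\end{enumerate}
\end{prop}

\begin{proof}
Statement~(\ref{it:block_elem}) is symmetric in $R_+$ and $R_-$, so assume the lids lie in $R_+$. Then $R_-(V_\sigma)$ is the preimage of a compact 1--manifold $b\subset\del B$ that meets every component of $\del B$. The manifold $V_\sigma$ is balanced exactly when $\chi(B)$ equals the number of arcs in $b$. There are two ways for this to happen. In the first, $B$ is a disc and $b$ is an arc, so $V_\sigma$ is a product ball. In the second, $B$ is an annulus or a M\"obius band and $b=\del B$. Then $\sigma=\varnothing$, and $V_\sigma$ is a solid torus with homotopically nontrivial sutures, hence a Seifert piece.

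For~(\ref{it:block_inv}), corollary~\ref{cor:elementary} and proposition~\ref{prop:squares}(\ref{it:state}) give $f_*P_\sigma(V)\doteq P_\sigma(V')$ for each $\sigma$ separately. If $V$ is not simply connected, at most one of these polynomials is nonzero, and we are done. If $V$ is simply connected, then $\del\co H_1(V,F_V)\to H_0(F_V)$ is injective. By Eq.~(\ref{eq:boundary}), the difference of the degrees of two generators is determined by their states. The same rule holds in $V'$, so the translations agree.
\end{proof}

\section{Cores}
\label{sec:cores}

\begin{defn}
A \emph{core} is a connected, balanced, taut sutured manifold, other than a ball, in which the boundary of every product disc bounds a disc in $\del M$.
\end{defn}

A core is irreducible, and $R_\pm$ are incompressible. It follows that no component of $R_\pm$ is a disc. Hence the disc in $\del M$ bounded by the boundary of a product disc meets $\Gamma$ in a single arc.

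\begin{thm}
\label{thm:cores}
If $f\co(M,R_-)\to(M',R'_-)$ is a homotopy equivalence of cores, then $f_*P(M)\doteq P(M')$.
\end{thm}

\subsection{The characteristic submanifold}
We use Johannson's theory of boundary patterns \cite{Joh}. An exposition is given in \cite[Chapter 2]{CM}.

Give $M$ the boundary pattern whose faces are the components of $R_-$. Its completion is obtained by adding the components of $R_+$. A properly embedded disc that meets $\Gamma$ transversely in at most three points meets it in zero or two. By the remarks above, its boundary bounds a disc in $\del M$ that is disjoint from $\Gamma$ or meets it in one arc. In Johannson's terminology, the completed pattern is \emph{useful}. Using collars, we can deform $f$, its inverse and the two homotopies so that the preimage of the negative region is always exactly the negative region. Then $f$ is an \emph{admissible} homotopy equivalence.

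Let $\V\subset M$ be the characteristic submanifold for the completed pattern, and let $E$ be the closure of its complement. The frontier $\V\cap E$ consists of squares, incompressible annuli disjoint from $\Gamma$, and incompressible tori. The \emph{faces} of a component $V$ of $\V$ are the components of its frontier, of $V\cap R_+$, and of $V\cap R_-$. Each $V$ has one of two structures. It may be a Seifert manifold, in which every face is a union of fibers. Or it may be an $I$--bundle whose lids are faces contained in $\del M$, and whose other faces are unions of fibers.

In this setting the Classification Theorem \cite[Theorem 24.2]{Joh} (see also \cite[Section 2.11]{CM}) reads as follows.

\begin{thm}[Johannson]
\label{thm:johannson}
After an admissible homotopy, $f$ restricts to an admissible homeomorphism $E\to E'$ and to an admissible homotopy equivalence $\V\to\V'$. The boundary patterns on these submanifolds consist of the components of the frontier and of the intersection with the negative region.
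\end{thm}

Thus $f|_E$ preserves the frontier, $R_-$, and therefore also $R_+$. The components of $\V$ and $\V'$ correspond bijectively. If $U\subset\del V$ is any union of frontier faces and negative faces, then $f\co(V,U)\to(V',U')$ is a homotopy equivalence of pairs.

\subsection{Proof of theorem~\ref{thm:cores}}
Cut $M$ along all annuli in the frontier of $\V$, adding sutures as in the definition of $M|A$. Do the same in $M'$, using the images under $f$ as the new sutures.

On each copy of a frontier annulus $A$, the new negative region is a deformation retract of $A$ if $\del A\subset R_+$. Otherwise it is a collar of the old negative region. So $f$ is still a homotopy equivalence $(V,R_-)\to(V',R'_-)$ for every component $V$ of $\V$. This remains true if any set of frontier squares is added to the negative regions. We sort the components into three types.

\emph{Type 1: the frontier of $V$ contains a square.} Then $V$ is an $I$--bundle. Next to the square there is a vertical face contained in $\del M$, and this face is adjacent to every lid. Adjacent faces in $\del M$ lie in opposite regions. Hence all lids lie in one region, and all vertical faces in $\del M$ lie in the other. In particular no frontier annulus of $V$ is a product annulus. After the cut, $V$ is a block, up to isotopy of the new sutures.

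\emph{Type 2: $V$ is disjoint from $\del M$.} Then $\del V$ consists of frontier tori. So $V'$ has no negative faces, and its frontier consists of tori. Since no component of $\del M'$ lies in $R'_+$, the manifold $V'$ is also of type 2. The map $f|_V$ is a homeomorphism on the boundary. By Waldhausen's theorem \cite[Theorem 6.1]{Wal} it is homotopic to a homeomorphism relative to the boundary, and we assume that it is one.

\emph{Type 3: all other components.} If $V$ is Seifert fibered, then after the cut it is a Seifert piece, whose open tori are its frontier tori. If $V$ is an $I$--bundle with lids in opposite regions, then it has no vertical faces in $\del M$. Its vertical boundary consists of product annuli, and after the cut it is a product. If $V$ is an $I$--bundle with all lids in one region, then after the cut it is a block without squares. By proposition~\ref{prop:blocks}(\ref{it:block_elem}), a component of type 3 is therefore either elementary, or a Seifert piece with open tori.

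Since $f$ matches the frontier components, it preserves the three types, and it preserves the presence of open tori. For $V$ of type 3, set $q(V)=P(V)$ if there are no open tori, and $q(V)=Q(V)$ otherwise. By corollary~\ref{cor:elementary} and proposition~\ref{prop:seifert}(\ref{it:Qinv}),
\begin{equation}
\label{eq:type3}
f_*q(V)\doteq q(V').
\end{equation}

Next we deal with the open tori. Let $T$ be one of them, in a Seifert piece $V$, and let $h_T\subset T$ be a regular fiber. In the base of $V$, join the image of $T$ to the image of $R_+$ by an arc. Let $A_T$ be the vertical annulus over the frontier of a neighborhood of the union of the arc and the image of $T$. We choose these annuli to be disjoint, and cut along all of them.

The cut along $A_T$ splits off a collar of $T$, whose new boundary torus has two sutures parallel to $h_T$. On the rest of $V$, it increases both $n$ and $\chi(B)$ by one. When all collars are removed we are left with a Seifert piece without open tori. By proposition~\ref{prop:seifert}(\ref{it:PQ}), its polynomial maps to $Q(V)$.

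Let $X$ be the union of $E$, the components of type 2, and the collars. Let $W$ be the union of the components of type 1, and let $F$ be the union of the frontier squares. Set $N=X\cup_FW$. Applying proposition~\ref{prop:annulus} to all the cuts gives
\begin{equation}
\label{eq:product}
P(M)\prod_A(1+c_A)\prod_T(1+h_T)\doteq P(N)\prod_{V\text{ of type 3}}q(V).
\end{equation}
Here $A$ runs over the frontier annuli that are not product annuli, $c_A$ is the core of $A$, and $T$ runs over the open tori. There is an identical formula for $M'$, and we compare the two.

The map $f$ matches the curves $c_A$. It is a homeomorphism on each open torus $T$, which is $\pi_1$--injective. By proposition~\ref{prop:seifert}(\ref{it:Qinv}), it takes the slope of $h_T$ to that of $h_{T'}$. So it extends over the collars to a homeomorphism $X\to X'$ preserving $F$, $R_+$ and $R_-$. By proposition~\ref{prop:squares}(\ref{it:natural}), it preserves the family $\{P_\sigma(X)\}$. By proposition~\ref{prop:blocks}(\ref{it:block_inv}), applied to each component of $W$, it preserves the family $\{P_\sigma(W)\}$. Proposition~\ref{prop:squares}(\ref{it:pairing}) now gives $f_*P(N)\doteq P(N')$.

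Together with Eq.~(\ref{eq:type3}), this shows that $f_*$ matches every factor of Eq.~(\ref{eq:product}) except possibly $P(M)$. The factors $1+c_A$ and $1+h_T$ are nonzero elements of an integral domain. Cancelling them gives $f_*P(M)\doteq P(M')$.\qed

\section{The general case}
\label{sec:general}

We now prove theorem~\ref{thm:main}. There is nothing to prove if both polynomials vanish. By symmetry we assume throughout this section that $P(M)\neq0$. We first split along spheres, and then along product discs.

\subsection{Twisted homology}
\begin{prop}
\label{prop:twisted}
Let $N$ be a connected irreducible sutured manifold. Then $P(N)\neq0$ if and only if $H_*(N,R_-;\rho)=0$ for some representation $\rho\co\pi_1(N)\to U(d)$ with $d\geq1$.
\end{prop}

\begin{proof}
Either condition implies that $N$ is balanced. For every $\rho$, the groups $H_0$ and $H_3$ of the pair vanish, because $R_-$ and $R_+$ are nonempty. So for balanced $N$ the second condition is equivalent to $H_1(N,R_-;\rho)=0$.

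Friedl and Kim \cite[Theorem 1.1]{FK} proved that an irreducible balanced sutured manifold, other than a ball or a solid torus, is taut if and only if there is a unitary $\rho$ with this property. Attaching two product handles avoids the exceptions. It changes neither of our conditions, by proposition~\ref{prop:known}(\ref{it:disc}) and excision. The claim follows from proposition~\ref{prop:known}(\ref{it:taut}).
\end{proof}

\subsection{Spheres}
Write the prime decomposition of $M$ as
\begin{equation*}
M=M_1\#\cdots\#M_k\#Y_1\#\cdots\#Y_l\#\,m(S^1\times S^2).
\end{equation*}
The $M_i$ are irreducible sutured manifolds, possibly balls. The $Y_j$ are closed, irreducible, and different from $S^3$. Let $Y_j(1)$ be the complement of a ball in $Y_j$, with one suture. The connected sum formulas of \cite[Section 9]{J06} are obtained by product disc decompositions, so by proposition~\ref{prop:known}(\ref{it:disc}) they give
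\begin{equation}
\label{eq:sum}
P(M)\doteq2^{k+m-1}\prod_iP(M_i)\prod_jP(Y_j(1)).
\end{equation}
In particular, every $M_i$ is balanced and taut.

Build a space $K$ as follows. Take the wedge of $m$ circles and of the classifying spaces of the groups $\pi_1(Y_j)$. Join the wedge point by an edge to an interior point of each $M_i$. The space $K$ is aspherical and contains $R_-$, and the pair $(K,R_-)$ has the group system of $M$. The components of $R_-$ are also aspherical. Therefore $\phi$ is induced by a homotopy equivalence of pairs
\begin{equation*}
f\co(K,R_-)\to(K',R'_-).
\end{equation*}

\begin{prop}
\label{prop:spheres}
The following statements hold.
\begin{enumerate}
\item\label{it:closed} We have $l=l'$, and after reordering, $\phi_*P(Y_j(1))\doteq P(Y'_j(1))$.
\item\label{it:alltaut} Every $M'_i$ is balanced and taut.
\item\label{it:count} We have $k+m=k'+m'$.
\end{enumerate}
\end{prop}

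\begin{proof}
Each $\pi_1(Y_j)$ is freely indecomposable, and is either finite and nontrivial, or of cohomological dimension 3. The groups $\pi_1(M_i)$ have cohomological dimension at most 2. By the uniqueness of the Grushko decomposition, $l=l'$, and after reordering $\phi$ takes $\pi_1(Y_j)$ to a conjugate of $\pi_1(Y'_j)$.

If these groups are infinite, the isomorphism is induced by a homeomorphism. This is the rigidity theorem for closed aspherical 3--manifolds \cite[Section 2.1]{AFW}, and proposition~\ref{prop:known}(\ref{it:mirror}) applies. If they are finite, both manifolds are spherical, hence L--spaces \cite[Proposition 2.3]{OS}. Then both polynomials equal the order of the first homology. This proves~(\ref{it:closed}).

For each $M_i$ choose a representation as in proposition~\ref{prop:twisted}. Taking direct sums, we may assume that they all have the same dimension $d$. Extend them to a unitary representation $\rho$ of $\pi_1(K)$ that is trivial on the other free factors. The pieces of $K$ are joined at points, so
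\begin{equation*}
H_2(K,R_-;\rho)\cong\bigoplus_iH_2(M_i,R_-;\rho)\oplus\bigoplus_jH_2(\pi_1(Y_j);\CC)^d.
\end{equation*}
The first sum vanishes. The representation $\rho'=\rho\phi^{-1}$ is trivial on each $\pi_1(Y'_j)$, so the same decomposition holds for $K'$. Comparing dimensions, we find that $H_2(M'_i,R'_-;\rho')=0$ for all $i$.

It follows that $\chi(M'_i,R'_-)\leq0$, with equality only if the twisted homology of this pair vanishes entirely. The sum of these Euler characteristics is $\frac12(\chi(R'_+)-\chi(R'_-))$, which is zero because $M'$ is balanced. So equality holds for all $i$, and~(\ref{it:alltaut}) follows from propositions~\ref{prop:twisted} and~\ref{prop:known}(\ref{it:taut}).

Finally, compute Euler characteristics using rational homology. Since the $M_i$ are balanced,
\begin{equation*}
\chi(K,R_-)=1-k-m+\sum_j\bigl(\chi(\pi_1(Y_j))-1\bigr).
\end{equation*}
By~(\ref{it:alltaut}) the same formula holds for $K'$, which gives~(\ref{it:count}).
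\end{proof}

\subsection{Product discs}
Decompose the $M_i$ along product discs with essential boundary for as long as possible. The process stops, since each step compresses the boundary, and the discs may be taken to be disjoint. By proposition~\ref{prop:known}, all resulting components are balanced and taut. So they are product balls and cores $C_1,\ldots,C_r$, and
\begin{equation}
\label{eq:cores}
\prod_iP(M_i)\doteq\prod_aP(C_a).
\end{equation}
By proposition~\ref{prop:spheres}(\ref{it:alltaut}) the same applies to $M'$, giving cores $C'_1,\ldots,C'_{r'}$.

\begin{prop}
\label{prop:match}
We have $r=r'$. After reordering, there are homotopy equivalences $(C_a,R_-)\to(C'_a,R'_-)$ that induce the restrictions of $\phi$, up to conjugation.
\end{prop}

\begin{proof}
Let $D$ denote doubling along the negative region. We first check that the double $DC$ of a core has incompressible boundary. Take a compressing disc that meets $R_-$ minimally. There are no circles of intersection, because $R_-$ is incompressible and $C$ is irreducible. An outermost arc would cut off a product disc in $C$. That disc is parallel to a disc in $\del C$ meeting $\Gamma$ in one arc, so the intersection could be reduced by an isotopy. Hence the compressing disc lies in one copy of $C$, contradicting the incompressibility of $R_+$.

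The manifold $DC$ is irreducible, and its boundary is nonempty and contains no spheres. Therefore $\pi_1(DC)$ is freely indecomposable, not cyclic, and of cohomological dimension 2.

The double of a product disc is a disc. So $\pi_1(DK)$ is the free product of the groups $\pi_1(DC_a)$, two copies of each $\pi_1(Y_j)$, and a free group. Apply the uniqueness of the Grushko decomposition to the homotopy equivalence $Df\co DK\to DK'$. We get $r=r'$, and after reordering $Df$ takes $\pi_1(DC_a)$ to a conjugate of $\pi_1(DC'_a)$. The folding map $DK\to K$ intertwines $Df$ with $f$, and sends $\pi_1(DC_a)$ onto $\pi_1(C_a)$. Hence $\phi$ takes $\pi_1(C_a)$ to a conjugate of $\pi_1(C'_a)$.

It remains to recover the negative region of $C=C_a$. Let $\widetilde K$ be the cover of $K$ with fundamental group $\pi_1(C)$. It consists of a copy of $C$ and simply connected branches, each attached to $C$ along one product disc or at one point. Let $\widetilde R$ be the preimage of $R_-$. Since $R_-$ is $\pi_1$--injective in $K$, the intersection of $\widetilde R$ with a branch has simply connected components. This intersection meets $C$ in at most one arc.

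Let $\widetilde R_0$ be the union of the components of $\widetilde R$ that are not simply connected. No component of $R_-(C)$ is a disc. So by the previous paragraph, the inclusion
\begin{equation*}
(C,R_-(C))\to(\widetilde K,\widetilde R_0)
\end{equation*}
is a homotopy equivalence of pairs. The same holds for $C'_a$. A lift of $f$ is a homotopy equivalence $(\widetilde K,\widetilde R)\to(\widetilde K',\widetilde R')$, and it necessarily matches $\widetilde R_0$ with $\widetilde R'_0$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:main}]
By Eqs.~(\ref{eq:sum}) and~(\ref{eq:cores}),
\begin{equation*}
P(M)\doteq2^{k+m-1}\prod_aP(C_a)\prod_jP(Y_j(1)),
\end{equation*}
and similarly for $M'$. The powers of two and the closed factors correspond by proposition~\ref{prop:spheres}. The remaining factors correspond by proposition~\ref{prop:match} and theorem~\ref{thm:cores}.
\end{proof}

\section{Examples}
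\label{sec:examples}

The first example shows that $\pi_1(M)$ alone is not enough. The other two show how much a group system can forget.

\begin{exm}
Take a solid torus with two sutures, each winding $p\geq1$ times around it. Both $\pi_1(M)$ and $\pi_1(R_-)$ are infinite cyclic. The dimension of $\SFH$ is $p$, which is the index of one group in the other.
\end{exm}

\begin{exm}
Let $M$ be the product of a pair of pants with $S^1$, with two vertical sutures on each boundary torus. Let $M'$ be the product of a once punctured torus with $S^1$, with six vertical sutures. In both cases the group system consists of $F_2\times\ZZ$ and three copies of its center. The manifolds have different numbers of boundary components, and both have $P\doteq(1+h)^4$.
\end{exm}

\begin{exm}
\label{exm:maslov}
Let $T$ be the torus knot $T_{3,4}$, and let $\overline T$ be its mirror image. Give the exteriors of $T\#T$ and $T\#\overline T$ two meridional sutures. Each knot group is the amalgam of two copies of the group of $T$ along a meridian, so the two group systems are isomorphic. The sutured Floer homology is knot Floer homology.

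By \cite{OS}, $\HFK(T)$ has five generators, with Alexander and Maslov gradings
\begin{equation*}
(3,0),\quad(2,-1),\quad(0,-2),\quad(-2,-5),\quad(-3,-6).
\end{equation*}
For $\overline T$ both gradings change sign. By the K\"unneth formula, both sums have a two-dimensional group in Alexander grading 3. For $T\#T$ it lies in Maslov grading $-2$. For $T\#\overline T$ it lies in Maslov gradings $2$ and $4$. Thus the group system does not determine the relative Maslov grading, even up to sign.
\end{exm}

\section{Applications}
\label{sec:applications}

\subsection{Seifert surfaces}
\begin{proof}[Proof of theorem~\ref{thm:knots}]
Let $S^3(S)$ be the sutured manifold complementary to $S$. It is connected and balanced. Exchanging $R_+$ and $R_-$ does not change the dimension of $\SFH$ \cite[Section 2]{FJR}, so we may take $R_-$ to be the negative push-off of $S$. The hypothesis then says that $S^3(S)$ and $S^3(S')$ have isomorphic group systems. By \cite[Theorem 1.5]{J08}, we have $\SFH(S^3(S))\cong\HFK(K,g)$, and likewise for $K'$. Apply theorem~\ref{thm:main}.
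\end{proof}

\subsection{Subgroups of free groups}
Let $G$ be a finitely generated free group. Call a subgroup $L\leq G$ \emph{sutured} if there are a balanced sutured handlebody $M$, with $R_-$ connected and incompressible, and an isomorphism $\pi_1(M)\to G$ that takes $\pi_1(R_-)$ to $L$. One subgroup can have many such realizations, with surfaces $R_-$ of different topological types.

\begin{cor}
For a sutured subgroup $L\leq G$, the polynomial $P(M)\in\ZZ[H_1(G)]$ is independent of the realization, up to multiplication by an element of $H_1(G)$. It is natural under automorphisms of $G$.
\end{cor}

\begin{proof}
Two realizations of $L$ give an isomorphism of group systems, so the first statement follows from theorem~\ref{thm:main}. Composing a realization of $L$ with an automorphism $\psi$ of $G$ gives a realization of $\psi(L)$, which proves the second.
\end{proof}

\end{document}
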